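\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\Sub}{\mathsf{Sub}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\sHom}{\underline{\mathsf{Hom}}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\Ker}{\mathsf{Ker}}
\DeclareMathOperator{\Cok}{\mathsf{Coker}}
\DeclareMathOperator{\rad}{\mathsf{rad}}
\DeclareMathOperator{\soc}{\mathsf{soc}}
\DeclareMathOperator{\gldim}{\mathsf{gl.dim}}
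\DeclareMathOperator{\hh}{\mathsf{hom}}
\newcommand{\md}{\text{--}\mathsf{mod}}
\newcommand{\kk}{\Bbbk}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kG}{\mathcal{G}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\kW}{\mathcal{W}}
\newcommand{\kX}{\mathcal{X}}
\newcommand{\lar}{\longrightarrow}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1}.}

\title[Endomorphism algebras and representation type]{On the endomorphism algebras of modules over tame and wild algebras: global dimension and matrix problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a homological characterization of the tame--wild dichotomy for finite dimensional algebras over an algebraically closed field. Over a tame algebra, every module is a direct summand of a generator--cogenerator whose endomorphism algebra has global dimension at most three. Over a wild algebra, no bound of this kind exists. Thus Iyama's refinement of the representation dimension is at most two, equal to three or infinite, according as the algebra is representation--finite, representation--infinite and tame, or wild. We give applications to derived categories of gentle algebras and to degenerations of modules.
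\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Drozd \cite{Drozd}, a finite dimensional algebra $A$ over an algebraically closed field $\kk$ is either tame or wild. Both notions are defined in terms of families of modules. For finite representation type there is also a homological criterion, due to Auslander \cite{Auslander}: $A$ is representation--finite if and only if some generator--cogenerator $C$ of $A\md$ satisfies $\gldim \End_A(C) \le 2$. The least value of $\gldim \End_A(C)$ over all generator--cogenerators is the \emph{representation dimension} of $A$. It is always finite \cite{IyamaFinite}, and it can be arbitrarily large \cite{RouquierExt}.

Tame algebras tend to behave homologically like curves. Burban and Drozd \cite{BD} proved that the derived category of a gentle or skew--gentle algebra has Rouquier dimension at most one, and conjectured the same bound for all derived--tame algebras. For module categories, Erdmann, Holm, Iyama and Schr\"oer \cite{EHIS} showed that special biserial algebras have representation dimension at most three. Recently, Chen, Chen, Wen and Xia \cite{CCWX} extended this bound to all tame algebras.

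However, neither invariant detects tameness. For instance, the algebras
\[
\kk[\varepsilon_1, \dots, \varepsilon_n]/(\varepsilon_1, \dots, \varepsilon_n)^2
\]
are wild for $n \ge 3$, yet they have derived dimension one \cite{BD} and representation dimension three \cite{Auslander}. Iyama \cite{IyamaRej} proposed a finer measure of the representation type, in which $A \oplus \DD A$ is replaced by an arbitrary module. Namely, he put
\[
r_A(Z) := \inf\bigl\{\gldim \End_A(C) \,\big|\, Z \in \add(C)\bigr\} \quad \mbox{and} \quad |r_A| := \sup_{Z \in A\md} r_A(Z),
\]
and showed that $|r_A|$ distinguishes tame from wild \emph{hereditary} algebras. The representation dimension is the single value $r_A(A \oplus \DD A)$. In this paper, we determine $|r_A|$ in general.

\begin{theorem}\label{T:Main}
Let $A$ be a finite dimensional algebra over an algebraically closed field. Then the following results are true.
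\begin{enumerate}
\item If $A$ is representation--finite, then $|r_A| \le 2$.
\item If $A$ is tame and representation--infinite, then $|r_A| = 3$. More precisely, every $A$--module is a direct summand of a generator--cogenerator $C$ with $\gldim \End_A(C) \le 3$.
\item If $A$ is wild, then $|r_A| = \infty$.
\end{enumerate}
In particular, $A$ is tame if and only if $|r_A| < \infty$.
\end{theorem}

The first statement and the lower bound in the second one are Auslander's theorem. The rest is proved in Theorems \ref{T:Tame} and \ref{T:Wild}.

The second statement has the following meaning. Given finitely many modules over a tame algebra, one can enlarge them to a single module $C$ such that \emph{every} module $M$ has a resolution
\[
0 \lar C_1 \lar C_0 \lar M \lar 0, \qquad C_0, C_1 \in \add(C),
\]
which stays exact under $\Hom_A(C, -)$. In other words, prescribing the values of finitely many functors leads, after a finite refinement, to a matrix problem without relations. The refinement does not depend on the dimension of $M$. In Section \ref{S:Applications} we draw the following consequences.
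\begin{itemize}
\item For a gentle algebra of finite global dimension, all complexes in a fixed range of degrees are cones of morphisms between sums of finitely many objects, compatibly with the morphisms from any prescribed complex.
\item Over a tame algebra, the vectors $\bigl(\dim \Hom_A(Z_i, M)\bigr)_{1 \le i \le s}$ span a rational polyhedral cone for any fixed modules $Z_1, \dots, Z_s$.
\item Over a tame algebra, the Hom--order coincides, up to passing to multiples, with the order given by virtual degenerations.
\end{itemize}

Let us describe the method. We enlarge $C$ step by step. At each step, the quotient of $A\md$ by $\add(C)$ is a torsion--free class over another algebra. That algebra need not be tame, but the torsion--free class is. The key result is that the radicals of the modules in a tame torsion--free class have only finitely many indecomposable summands (Proposition \ref{P:RadFinite}). For the whole module category of a tame algebra, this was proved in \cite{CCWX}, and the idea of studying radicals layer by layer is taken from that work. In a torsion--free class one cannot pass to quotients, so a different argument is needed. Ours is a reduction to the five subspace problem. It allows us to add rigid modules and homogeneous bricks to $C$. The general case follows by induction on the dimension, using Crawley-Boevey's theorem on homogeneous modules \cite{CB88}.

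For wild algebras, we extract commuting operators from a generic module and apply a Koszul complex argument. The latter goes back to Rouquier \cite{RouquierExt, RouquierDim}; related arguments appear in \cite{IyamaRej, KK, Oppermann}.

\section{Generalities on hereditary generators}\label{S:Generalities}

Throughout, $\kk$ is an algebraically closed field and algebras are finite dimensional over $\kk$. Unless stated otherwise, modules are finite dimensional left modules. We write $\DD = \Hom_\kk(-, \kk)$ and $\hh(M, N) = \dim_\kk \Hom(M, N)$. The category $\Sub(Y)$ consists of the submodules of modules in $\add(Y)$. A \emph{torsion--free class} is a class of modules closed under submodules and extensions. An indecomposable module $X$ is \emph{homogeneous} if $\tau X \cong X$, where $\tau$ is the Auslander--Reiten translation. We refer to \cite{ARS} for standard facts of Auslander--Reiten theory.

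\subsection{Hereditary modules}

\begin{definition}
A module $C$ is \emph{hereditary} if, for every module $M$, the kernel of a right $\add(C)$--approximation of $M$ belongs to $\add(C)$. We say that $C$ \emph{contains} $Z$, or \emph{extends} $Z$, if $Z \in \add(C)$.
\end{definition}

Let $C$ be a generator--cogenerator and $n \ge 1$. By \cite{Auslander}, we have $\gldim \End_A(C) \le n+1$ if and only if every module has a $\Hom_A(C,-)$--exact resolution of length at most $n-1$ by modules in $\add(C)$. In particular, $C$ is hereditary if and only if $\gldim \End_A(C) \le 3$.

\begin{lemma}\label{L:LeftRight}
Assume that every $N \in \Sub(C)$ admits an exact sequence
\[
0 \lar N \lar C^0 \lar C^1 \lar 0
\]
with $C^0, C^1 \in \add(C)$, whose first map is a left $\add(C)$--approximation. Then $C$ is hereditary.
\end{lemma}

\begin{proof}
Let $N$ be the kernel of a right approximation $C_0 \to M$. The inclusion $N \to C_0$ extends to $u\colon C^0 \to C_0$. The induced map $C^1 \to M$ lifts to $C_0$. Subtracting from $u$ the resulting composition $C^0 \to C^1 \to C_0$, we get a retraction of $N \to C^0$.
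\end{proof}

Let $C$ be a generator of $A\md$. A short exact sequence is \emph{$C$--exact} if it remains exact under $\Hom_A(C,-)$. The classes of such sequences form a subfunctor $\Ext_C$ of $\Ext^1_A$; see \cite{AuslanderSolberg}. If $C_0 \to M$ is a right $\add(C)$--approximation with kernel $K$, then
\begin{equation}\label{E:ExtC}
\Ext_C(M, N) \cong \Cok\bigl(\Hom_A(C_0, N) \lar \Hom_A(K, N)\bigr).
\end{equation}
Let $\sHom_C$ denote morphisms modulo those factoring through $\add(C)$. Auslander's defect formula \cite[Theorem IV.4.1]{ARS} has two consequences. Firstly, a sequence is $C$--exact if and only if it remains exact under $\Hom_A(-, \tau C)$. Secondly,
\begin{equation}\label{E:AR}
\Ext_C(M, N) \cong \DD \sHom_C(\tau^{-1} N, M).
\end{equation}
If $C$ is hereditary, then (\ref{E:ExtC}) and the horseshoe lemma show that $\Ext_C$ is right exact in each variable on $C$--exact sequences.

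\begin{lemma}\label{L:Dual}
Let $C$ be a hereditary generator of $A\md$. Then $C^\dagger := \DD(\tau C \oplus \DD A)$ is a hereditary generator over the opposite algebra. A sequence is $C$--exact if and only if its dual is $C^\dagger$--exact.
\end{lemma}

\begin{proof}
The second statement follows from the defect formula. Put $I = \tau C \oplus \DD A$. A left $\add(I)$--approximation of any module $N$ gives a $C$--exact sequence $0 \to N \to I^0 \to I^1 \to 0$. Since $\Ext_C(-, I^0) = 0$, right exactness gives $\Ext_C(-, I^1) = 0$. Hence the analogous sequence starting at $I^1$ splits, and $I^1 \in \add(I)$.
\end{proof}

\subsection{Tame classes of modules}

\begin{definition}\label{D:Tame}
A class $\kG$ of modules over an algebra is \emph{tame} if there exists a constant $c$ with the following property. Let $(M_t)_{t \in T}$ be an algebraic family of $d$--dimensional modules in $\kG$, where $T$ is an irreducible variety. If every isomorphism class occupies a subset of $T$ of dimension at most $e$, then $\dim T \le e + cd$.
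\end{definition}

If $A$ is a tame algebra, then $A\md$ is a tame class with $c = 1$. Indeed, forming direct sums of one--parameter families, we cover all $d$--dimensional modules by finitely many families with bases of dimension at most $d$.

\begin{remark}\label{R:Transfer}
Let $M \mapsto M'$ be an assignment from a class $\kG$ to a tame class. Assume that $M' \cong N'$ implies $M \cong N$, and that $\dim M'$ is bounded by a fixed multiple of $\dim M$. Assume also that $M'$ is the kernel or the cokernel of a morphism depending algebraically on $M$. Then $\kG$ is tame. Indeed, over a dense open subset of $T$, the modules $M'_t$ again form an algebraic family.
\end{remark}

\subsection{The stable category of a hereditary generator}

Let $C$ be a hereditary generator of $A\md$. We identify the modules over $\Gamma := \End_A(C)^\circ$ with contravariant functors on $\add(C)$. The assignment $X \mapsto \nu X := \DD\Hom_A(X,-)$ is an equivalence between $\add(C)$ and the category of injective $\Gamma$--modules.

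Call a morphism $f\colon C_1 \to C_0$ in $\add(C)$ \emph{admissible} if it is the first map of a $C$--exact sequence. Consider the covariant functor
\[
\Theta(X) := X \oplus \Ext^1_A(C, X)
\]
on $\add(C)$. Then $f$ is admissible if and only if $\Theta(f)$ is injective. Every $A$--module $M$ is the cokernel of an admissible morphism $f$, and we put
\[
\Phi(M) := \DD \Ext_C(M, -)\big|_{\add(C)} = \Ker(\nu f).
\]

\begin{proposition}\label{P:Stable}
The following results are true.
\begin{enumerate}
\item The functor $\Phi$ induces an equivalence between $A\md/[\add(C)]$ and a torsion--free class $\kF$ in $\Gamma\md$. If $A$ is tame, then $\kF$ is tame.
\item If $\Ext_C(N, M) = 0$, then $\Ext^1_\Gamma(K, \Phi M) = 0$ for all $K \in \Sub(\Phi N)$.
\item If $\Phi(R)$ is a hereditary $\Gamma$--module, then $C \oplus R$ is a hereditary $A$--module.
\end{enumerate}
\end{proposition}

\begin{proof}
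(1) Let $M$ and $M'$ be the cokernels of admissible morphisms $f$ and $f'$. A morphism $\Phi M \to \Phi M'$ extends to the injective copresentations $\nu f$ and $\nu f'$, so $\Phi$ is full. A chain map $(u_1, u_0)$ from $f$ to $f'$ induces zero on $\Phi M$ if and only if $u_1 = hf$ for some $h$. In that case $u_0 - f'h$ factors through $M$, so the induced map $M \to M'$ factors through $\add(C)$. Conversely, $\Phi(C) = 0$.

Since $\Theta(X) \cong \Hom_\Gamma(\DD\Theta, \nu X)$, a morphism $f$ is admissible if and only if $\Hom_\Gamma\bigl(\DD\Theta, \Ker(\nu f)\bigr) = 0$. Hence the essential image of $\Phi$ is the torsion--free class
\[
\kF = \bigl\{K \,\big|\, \Hom_\Gamma(\DD\Theta, K) = 0\bigr\}.
\]
For $K \in \kF$, the standard copresentation $\Hom_\kk(\Gamma, K) \to \Hom_\kk(\Gamma \otimes \Gamma, K)$ has the form $\nu f_K$, where $f_K$ is admissible and depends algebraically on $K$. Tameness of $\kF$ follows from Remark \ref{R:Transfer}, applied to $K \mapsto \Cok(f_K)$.

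(2) We have $\Hom_\Gamma(\Phi N, \nu X) \cong \Ext_C(N, X)$ for $X \in \add(C)$. So the cokernel of $\Hom_\Gamma(\Phi N, \nu f)$ is $\Ext_C(N, M) = 0$. Since $\nu C_0$ is injective, the map $\Hom_\Gamma(K, \nu f)$ is surjective for every $K \in \Sub(\Phi N)$. The group $\Ext^1_\Gamma(K, \Phi M)$ embeds into its cokernel.

(3) A right $\add(C \oplus R)$--approximation gives a $C$--exact sequence $0 \to N \to E \to M \to 0$. The sequence $0 \to \Phi N \to \Phi E \to \Phi M$ is exact. Its last map is a right $\add(\Phi R)$--approximation, because $\Phi$ is full. Hence $\Phi N \in \add(\Phi R)$, and $N \in \add(C \oplus R)$ by (1).
\end{proof}

\section{Tame torsion--free classes and the five subspace problem}\label{S:Radicals}

In this section, $\Lambda$ is an algebra with radical $J$, and $\kG$ is a tame torsion--free class in $\Lambda\md$ containing $\Lambda$. The algebra $\Lambda$ may be wild. Our goal is the following result.

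\begin{theorem}\label{T:Base}
There exists $R \in \kG$ containing $\Lambda$ such that every $M \in \kG$ admits an exact sequence $0 \to R_1 \to R_0 \to M \to 0$ with $R_0, R_1 \in \add(R)$, in which $R_0 \to M$ is a right $\add(R)$--approximation.
\end{theorem}

\subsection{Radicals of modules}
Let $\kX$ be the category of all direct summands of the modules $JY$, where $Y \in \kG$.

\begin{lemma}\label{L:Bounded}
The indecomposable modules in $\kX$ have bounded dimension.
\end{lemma}

\begin{proof}
Assume the contrary. Let $i \ge 1$ be maximal such that $\dim J^{i-1}X$ is unbounded, as $X$ runs through the indecomposable modules in $\kX$. Below, ``bounded'' means bounded independently of $X$. In particular, $\dim J^i X$ is bounded.

Choose $Y \in \kG$ and a decomposition $JY = X \oplus X'$, with $X$ indecomposable and $\dim J^{i-1}X$ sufficiently large. Let $\pi\colon JY \to X$ be the projection. Since $\End_\Lambda(X)$ is local, $X$ has a basis $u_1, u_2, \dots$ such that every subspace $X_p := \langle u_1, \dots, u_p\rangle$ is stable under $\End_\Lambda(X)$. The \emph{leading position} of a non--zero element of $X$ is the index of its last non--zero coordinate. The leading positions of a subspace are those of its non--zero elements; their number equals its dimension.

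\step{1} We construct submodules $X \subseteq Y_a \subseteq Y$ for $0 \le a \le 5$, with $\dim Y_a/X$ bounded. We denote by $U_a$ the image of $Y_a$ in $Y/JY$.

Since $J^iX \subseteq J^{i+1}Y$, we may adjoin boundedly many elements to $X$ and obtain $Y_0$ with $J^iX \subseteq J^{i+1}Y_0$. Put $L_0 := \pi(J^iY_0)$. This subspace has bounded dimension and contains $J^iX$.

Let $b_1, \dots, b_r$ be a basis of $J^i$. For $a = 1, \dots, 5$ in turn, choose $(y_1, \dots, y_r) \in Y^r$ with the following properties.
\begin{itemize}
\item The element $x_a := \sum_q b_q y_q$ is non--zero and belongs to $X$.
\item The subspace $L_a := \sum_q \pi(J^i y_q)$ has zero coordinates at all leading positions of $L_0, \dots, L_{a-1}$.
\item The classes of the $y_q$ lie in a fixed submodule of $Y/JY$ complementary to $U_0 + \dots + U_{a-1}$.
\end{itemize}
Such a choice exists. Indeed, the last two properties impose boundedly many linear conditions on $Y^r$, whereas every element of the large space $J^{i-1}X \subseteq J^iY$ has the form $\sum_q b_qy_q$. Put $Y_a := X + \sum_q \Lambda y_q$.

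The subspaces $L_0, \dots, L_5$ have pairwise disjoint sets of leading positions, so their sum is direct. The sum of $U_0, \dots, U_5$ is direct as well. Moreover,
\begin{equation}\label{E:Projections}
\pi(J^iY_a) = J^iX + L_a \quad (0 \le a \le 5), \qquad x_a \in L_a \cap J^iY_a \quad (1 \le a \le 5).
\end{equation}
Let $p_a$ be the leading position of $x_a$.

\step{2} Put $X'_a := Y_a \cap X'$. Then $Y_a \cap JY = X \oplus X'_a$, and $\dim X'_a$ is bounded. Replace $Y_a$ by a submodule which is minimal among those containing $X \oplus X'_a$ and having the same $J^iY_a$. This preserves everything established in Step 1. We claim that now
\begin{equation}\label{E:Minimal}
y \in Y_a \;\mbox{ and }\; J^iy \subseteq J^iX + J^{i+1}Y_a \quad \Longrightarrow \quad y \in X \oplus X'_a.
\end{equation}
The elements satisfying the hypothesis form a submodule $Y_a^\circ$. Suppose that it is not contained in $X \oplus X'_a$. As $U_a$ is semi--simple, there is a proper submodule $Y'_a$ of $Y_a$ containing $X \oplus X'_a$ with $Y'_a + Y_a^\circ = Y_a$. Then $J^iY_a = J^iY'_a + J^{i+1}Y_a$. Nakayama's lemma gives $J^iY_a = J^iY'_a$, contradicting minimality.

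\step{3} Let $W$ be a vector space with subspaces $V_1, \dots, V_5$, and put $V_0 := W$. Let $E = E(W; V_1, \dots, V_5)$ be the quotient of $\bigoplus_{a=0}^5 Y_a \otimes V_a$ obtained by identifying each $X \otimes V_a$ with its image in $X \otimes W \subseteq Y_0 \otimes W$. It contains the submodule
\[
E_1 := (X \otimes W) \oplus \bigoplus_{a=0}^5 X'_a \otimes V_a,
\]
and $E/E_1 = \bigoplus_a U_a \otimes V_a$. We also write $\pi$ for the projection $E_1 \to X \otimes W$.

Since the sum of the $U_a$ is direct, the kernel of the natural map $E \to Y \otimes W$ lies in $E_1$. Thus both its kernel and its image belong to $\kG$. Hence $E \in \kG$.

\step{4} We compute the submodule
\[
E^\circ := \bigl\{e \in E \,\big|\, J^ie \subseteq J^{i+1}E\bigr\}.
\]
It is preserved by isomorphisms, and it contains $J^iE$ because $i \ge 1$.

We have $\pi(J^{i+1}Y_a) \subseteq J^iX$. So $J^iX + J^{i+1}Y_a = J^iX \oplus N_a$ for a submodule $N_a \subseteq X'_a$. By the choice of $Y_0$,
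\[
J^{i+1}E = (J^iX \otimes W) \oplus \bigoplus_{a=0}^5 N_a \otimes V_a.
\]
Let $e = \sum_a e_a \in E^\circ$ with $e_a \in Y_a \otimes V_a$, and let $b \in J^i$. Then $\sum_a \pi(be_a) \in J^iX \otimes W$. By (\ref{E:Projections}) and the directness of $L_0 + \dots + L_5$, each $\pi(be_a)$ lies in $J^iX \otimes V_a$. The other component of $be_a$ lies in $N_a \otimes V_a$. Now (\ref{E:Minimal}) gives $e \in E_1$. Therefore,
\[
E^\circ = (X \otimes W) \oplus \bigoplus_{a=0}^5 X^\circ_a \otimes V_a, \qquad X^\circ_a := \bigl\{x \in X'_a \,\big|\, J^ix \subseteq N_a\bigr\}.
\]
The modules $X_a^\circ$ have bounded dimension, so none of them has $X$ as a direct summand.

\step{5} We recover the subspaces $V_a$ from $E$. For a module $M$, let $F_p(M)$ be the sum of the subspaces $g(X_p)$ over all $g\colon X \to M$. Let $F'_p(M)$ be the sum of all $g(X_{p-1})$ and of those $g(X_p)$ for which $g$ is not a split monomorphism. By Step 4, for every $p$ we have
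\[
F_p(E^\circ)/F'_p(E^\circ) \cong \Hom_\Lambda(X, E^\circ)/\rad(X, E^\circ) \cong W,
\]
where the first isomorphism is natural. The map $F_p(E^\circ) \to W$ sends $e$ to the coefficient of $u_p$ in $\pi(e) \in X_p \otimes W$.

We claim that the image of $J^iE \cap F_{p_a}(E^\circ)$ in $W$ is $V_a$. It contains $V_a$, because $x_a \otimes V_a \subseteq J^iE$. Conversely, $\pi(J^iE) \subseteq \bigoplus_{c=0}^5 L_c \otimes V_c$. Choose bases of the spaces $L_c$ whose elements all have different leading positions. An element of this sum which lies in $X_{p_a} \otimes W$ involves no basis vector with leading position greater than $p_a$. The basis vector with leading position $p_a$ belongs to $L_a$. So the coefficient of $u_{p_a}$ lies in $V_a$, as claimed.

Consequently, the isomorphism class of $E$ determines that of the system $(W; V_1, \dots, V_5)$. Take $\dim W = 2m$ and $\dim V_a = m$. Over an affine chart of $\mathsf{Gr}(m, 2m)^5$ we obtain a family in $\kG$ whose base has dimension $5m^2$. Each isomorphism class occupies a subset of dimension at most $4m^2$, whereas $\dim E$ grows linearly in $m$. This contradicts the tameness of $\kG$.
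\end{proof}

\begin{proposition}\label{P:RadFinite}
The category $\kX$ has only finitely many indecomposable objects, up to isomorphism.
\end{proposition}

\begin{proof}
Let $Z$ be a module with generators $z_l$, and let $a_q$ be a basis of $J$. Adjoin to $Z$ new generators $y_{lq}$ subject to the relations $z_l = \sum_q a_qy_{lq}$. Let $Y_Z$ be the largest quotient of the resulting module which lies in $\kG$. We get a map $Z \to JY_Z$ with the following property:
\begin{equation}\label{E:Free}
\mbox{every map $Z \to JY$ with $Y \in \kG$ is induced by a map $Y_Z \to Y$.}
\end{equation}
In particular, $Z \to JY_Z$ is a left $\kX$--approximation.

For an indecomposable $X \in \kX$, compose its left almost split map in $\Lambda\md$ with such an approximation. This gives a radical map $X \to X^+$ in $\kX$, through which every radical map from $X$ to $\kX$ factors. We extend the notation $X^+$ additively.

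Now we use the usual proof of the first Brauer--Thrall theorem. Let $d$ be the bound from Lemma \ref{L:Bounded}, and put $X_0 = JY_\Lambda$. Every indecomposable $X \in \kX$ receives a non--zero map from $\Lambda$, hence from $X_0$. Suppose that $X$ is not a summand of any of the first $2^d$ modules $X_0, X_0^+, X_0^{++}, \dots$ Then there is a non--zero composition of $2^d$ non--isomorphisms between indecomposable modules of dimension at most $d$. This contradicts the Harada--Sai lemma.
\end{proof}

\subsection{Proof of Theorem \ref{T:Base}}
Call a short exact sequence $0 \to L \to E \to M \to 0$ in $\kG$ \emph{$J$--split} if the sequence $0 \to JL \to JE \to JM \to 0$ is split exact. Its epimorphism is then called a \emph{$J$--deflation}. Explicitly, a surjection $p\colon E \to M$ is a $J$--deflation if $JE \to JM$ splits and $\Ker(p) \cap JE = J\Ker(p)$. From this description one sees that $J$--deflations are closed under direct sums and compositions, and that $p$ is a $J$--deflation whenever $(0, p)\colon E' \oplus E \to M$ is one.

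\step{1} A sequence in $\kG$ is $J$--split if and only if its class lies in
\[
\EE(M, L) := \mathsf{Im}\bigl(\Ext^1_\Lambda(M/JM, JL) \lar \Ext^1_\Lambda(M, L)\bigr).
\]
Indeed, suppose that $JE = JL \oplus K$ with $K \cong JM$. Then our sequence is the pull--back of the extension $E/K$ of $M/JM$ by $L$. Since $E/JE$ is semi--simple, this extension is induced from one by $JL$. Conversely, for a class in $\EE(M, L)$, the middle term contains a submodule $JL \oplus K$ with semi--simple quotient, where $K$ maps isomorphically onto $JM$. This submodule must be $JE$.

In particular, $J$--deflations are stable under pull--back along morphisms in $\kG$.

\step{2} There exists $R \in \kG$ such that every $M \in \kG$ admits a $J$--deflation from $\add(R)$. Let $R$ be the direct sum of the following modules:
\begin{itemize}
\item $\Lambda$;
\item the modules $Y_X$, for the finitely many indecomposable $X \in \kX$;
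\item the largest quotient of $\tau^{-1}(\Lambda/J)$ lying in $\kG$.
\end{itemize}
Let $p\colon E \to M$ be a right $\add(R)$--approximation. It is surjective. By (\ref{E:Free}), the inclusion of each indecomposable summand of $JM$ lifts to $JE$, so $JE \to JM$ splits. Every map $\tau^{-1}(\Lambda/J) \to M$ lifts to $E$. By the defect formula, every map $\Ker(p) \to \Lambda/J$ therefore extends to $E$. Hence $\Ker(p) \cap JE = J\Ker(p)$.

\step{3} Among the modules with the property of Step 2, choose $R$ with the least number of indecomposable summands. We claim that $\EE(R, L) = 0$ for all $L \in \kG$.

Otherwise, some indecomposable summand $Q$ of $R = Q \oplus R'$ admits a non--split $J$--deflation. Composing it with a $J$--deflation from $\add(R)$, we get a $J$--deflation $p\colon Q^n \oplus R'' \to Q$ with $R'' \in \add(R')$, whose restriction to $Q^n$ is radical. Compose $p$ with $p^{\oplus n} \oplus 1_{R''}$ and iterate. Since $\rad \End_\Lambda(Q)$ is nilpotent, the restriction to the copies of $Q$ eventually vanishes. So $Q$ admits a $J$--deflation from $\add(R')$, contradicting minimality.

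\step{4} Let $0 \to N \to R_0 \to M \to 0$ be $J$--split with $R_0 \in \add(R)$. By Steps 1 and 3, the map $R_0 \to M$ is a right $\add(R)$--approximation. The map $N/JN \to R_0/JR_0$ is a split monomorphism, so $\EE(R_0, L) \to \EE(N, L)$ is surjective for all $L \in \kG$. Thus $\EE(N, L) = 0$. Hence a $J$--deflation from $\add(R)$ onto $N$ splits, and $N \in \add(R)$. Finally, $\Lambda \in \add(R)$ because $\Lambda$ is projective. \qed

\section{Hereditary generators of tame algebras}\label{S:Tame}

In this section, $A$ is a tame algebra with radical $J$.

\subsection{Rigid modules and homogeneous bricks}

\begin{lemma}\label{L:Cotilting}
Let $\kF$ be a tame torsion--free class in $\Gamma\md$. Let $Y \in \kF$ be such that $\Ext^1_\Gamma(N, Y) = 0$ for all $N \in \Sub(Y)$. Then there exists $R \in \Sub(Y)$ which contains $Y$ and satisfies the hypothesis of Lemma \ref{L:LeftRight}.
\end{lemma}

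\begin{proof}
The category $\Sub(Y)$ is a torsion--free class. The direct sum $T$ of its indecomposable Ext--injective objects contains $Y$, and it is a cotilting module of injective dimension at most one over $\Gamma/\mathsf{ann}(Y)$; see \cite{AuslanderSmalo, Smalo} or \cite[Section 2]{AIR}. Put $\Lambda = \End_\Gamma(T)$. By the Brenner--Butler theorem \cite[Chapter VI]{ASS}, the functors $\Hom_\Gamma(-, T)$ and $\Hom_\Lambda(-, T)$ are mutually inverse exact dualities between $\Sub(Y)$ and the torsion--free class $\kG = \Sub({}_\Lambda T)$. They exchange $T$ and $\Lambda$. By Remark \ref{R:Transfer}, the class $\kG$ is tame. It remains to apply Theorem \ref{T:Base} to $\kG$ and to dualize.
\end{proof}

\begin{proposition}\label{P:Extend}
Let $C$ be a hereditary generator of $A\md$.
\begin{enumerate}
\item If $\Ext_C(Y, Y) = 0$, then $C$ has a hereditary extension containing $Y$, and also one containing $\tau^{-1}Y$.
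\item If $X$ is homogeneous and $\sHom_C(X, X) = \kk$, then $C$ has a hereditary extension containing $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the notation of Proposition \ref{P:Stable}.

(1) By Proposition \ref{P:Stable}(2), Lemma \ref{L:Cotilting} applies to $\Phi Y$. By Lemma \ref{L:LeftRight}, the module $\Phi Y$ is contained in a hereditary $\Gamma$--module belonging to $\kF$. Proposition \ref{P:Stable}(3) gives the first extension.

Applying this to $C^\dagger$ and $\DD Y$, we get a hereditary generator $C^\sharp$ over the opposite algebra containing both. By Lemma \ref{L:Dual}, the module $(C^\sharp)^\dagger = \tau^{-1}(\DD C^\sharp) \oplus A$ is hereditary. It contains $C$ and $\tau^{-1}Y$.

(2) Put $B = \Phi X$. Then $\End_\Gamma(B) = \kk$. So every module in $\Sub(B)$ is a direct sum of copies of $B$ and of a module in
\[
\mathcal{S} := \bigl\{N \in \Sub(B) \,\big|\, \Hom_\Gamma(B, N) = 0\bigr\}.
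\]
Let $N = \Phi(N') \in \mathcal{S}$. Since $\tau^{-1}X \cong X$, formula (\ref{E:AR}) gives $\Ext_C(N', X) = 0$. Hence $\Ext^1_\Gamma(N, B) = 0$.

Let $I$ be an injective cogenerator of $\Gamma\md$. Let $\mathsf{ev}\colon B^e \to I$ be the map given by a basis of $\Hom_\Gamma(B, I)$, and let $Y$ be its kernel. Then $Y \in \mathcal{S}$.

For $N \in \mathcal{S}$, choose a left $\add(B)$--approximation $N \subseteq B^n$ and an embedding $B^n/N \subseteq I^m$. The map $B^n \to I^m$ lifts along $\mathsf{ev}^{\oplus m}$ to a scalar matrix $\psi\colon B^n \to B^{em}$, and $\psi(N) \subseteq Y^m$. This matrix is injective, since otherwise $N$ would contain a copy of $B$. So $\psi$ has a left inverse. It follows that $\mathcal{S} = \Sub(Y)$, and that every map $N \to B$ factors through $\add(Y)$.

Moreover, every map $N \to I$ extends to $B^n$, and therefore lifts along $\mathsf{ev}$. Hence $\Ext^1_\Gamma(N, Y)$ embeds into $\Ext^1_\Gamma(N, B^e) = 0$.

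Let $R \in \mathcal{S}$ be the module which Lemma \ref{L:Cotilting} provides for $Y$. For $N \in \mathcal{S}$, a left $\add(R)$--approximation is also a left $\add(R \oplus B)$--approximation. Thus $R \oplus B$ satisfies the hypothesis of Lemma \ref{L:LeftRight}, and we conclude by Proposition \ref{P:Stable}(3).
\end{proof}

\begin{definition}
A hereditary $A$--module is \emph{large} if it contains $A \oplus J \oplus A/J \oplus \DD A$.
\end{definition}

\begin{lemma}\label{L:Large}
Large hereditary modules exist. If $C$ is one, then $\dim \tau^{-1}M$ is determined by the numbers $\hh(C', M)$ with $C' \in \add(C)$.
\end{lemma}

\begin{proof}
The quotients of the modules $J^{\oplus n}$ are exactly the radicals of $A$--modules. By Proposition \ref{P:RadFinite}, they form a category $\add(X)$; this is the finiteness result of \cite{CCWX}.

Let $t(M) \supseteq JM$ be the sum of the images of all maps $J \to M$, and let $P \to M$ lift a projective cover of $M/t(M)$. Then $t(M) \oplus P \to M$ is a right $\add(A \oplus X)$--approximation with kernel $JP$. So $A \oplus X$ is hereditary. It contains $J$ and all non--injective simple modules. By Proposition \ref{P:Extend}(1), it has a hereditary extension containing $\DD A$, and this extension is large.

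A minimal injective copresentation $I^0 \to I^1$ of $M$ gives an exact sequence
\[
0 \to \Hom_A(\DD A, M) \to \Hom_A(\DD A, I^0) \to \Hom_A(\DD A, I^1) \to \tau^{-1}M \to 0.
\]
Let $S = P/JP$ be simple. Its injective hull occurs $\hh(S, M)$ times in $I^0$. In $I^1$, it occurs
\[
\dim \Ext^1_A(S, M) = \hh(JP, M) - \hh(P, M) + \hh(S, M)
\]
times. This proves the second statement.
\end{proof}

\subsection{Multiplicities of non--homogeneous summands}
We say that $C$ \emph{counts} an indecomposable module $W$ if the multiplicity of $W$ as a direct summand of any module $M$ is determined by the numbers $\hh(C', M)$ with $C' \in \add(C)$. This property passes to extensions of $C$.

\begin{lemma}\label{L:Count}
Let $C$ be a large hereditary module containing an indecomposable module $W$, which is neither injective nor homogeneous. Then some hereditary extension of $C$ counts $W$.
\end{lemma}

\begin{proof}
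Consider the almost split sequence
\[
\xi\colon \quad 0 \lar W \stackrel{\imath}{\lar} E \stackrel{p}{\lar} Y \lar 0.
\]
The multiplicity of $W$ in $M$ is $\hh(W, M) - \hh(E, M) + \hh(Y, M)$. Every module contained in $C$ has no $C$--exact self--extensions. Applying Proposition \ref{P:Extend}(1) twice, we may therefore assume that $C$ contains $Y = \tau^{-1}W$ and $\tau^{-1}Y$. By the same proposition, it now suffices to prove that $\Ext_C(E, E) = 0$.

Let $C^\circ$ be obtained from $C$ by deleting all summands isomorphic to $Y$. It is a generator, and $\xi$ is $C^\circ$--exact. Since $\tau^{-1}Y \not\cong Y$, formula (\ref{E:AR}) gives $\Ext_{C^\circ}(Y, Y) = 0$.

The algebra $\End_A(C)$ has finite global dimension, so its quiver has no loops \cite{Igusa}. Hence the radical of the local algebra $\sHom_{C^\circ}(Y, Y)$ equals its own square. Thus this algebra is $\kk$. By (\ref{E:AR}), we get $\Ext_{C^\circ}(Y, W) = \kk\xi$.

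Let $\eta \in \Ext_C(E, E)$. As $W \in \add(C)$, we have $\imath^*\eta = 0$. So $\eta = p^*\zeta$ for some $\zeta \in \Ext^1_A(Y, E)$. Every map $C^\circ \to Y$ factors through $p$, so $\zeta$ is $C^\circ$--exact. Then $p_*\zeta \in \Ext_{C^\circ}(Y, Y) = 0$, and hence $\zeta = \imath_*\omega$ with $\omega \in \Ext^1_A(Y, W)$.

The map $\Ext^1_A(C^\circ, W) \to \Ext^1_A(C^\circ, E)$ is injective, because $\xi$ is $C^\circ$--exact. It follows that $\omega$ is $C^\circ$--exact. Thus $\omega \in \kk\xi$, so that $\zeta = 0$ and $\eta = 0$.
\end{proof}

\subsection{The main theorem for tame algebras}
We use the following theorem of Crawley-Boevey \cite[Theorem D]{CB88}. Over a tame algebra, all but finitely many indecomposable modules of any given dimension are homogeneous.

\begin{theorem}\label{T:Tame}
Let $A$ be a tame algebra, $C$ be a large hereditary module and $Z$ be an arbitrary module. Then $C$ has a hereditary extension containing $Z$. In particular, $r_A(Z) \le 3$.
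\end{theorem}

\begin{proof}
We argue by induction on $n = \dim Z$, for all $C$ simultaneously. Direct summands can be added one after another, so we may assume that $Z$ is indecomposable. Suppose that no hereditary extension of $C$ contains $Z$. This assumption persists when we replace $C$ by a hereditary extension.

\step{1} The images of the radical endomorphisms of $Z$ span a proper submodule. By induction, we may assume that $C$ contains it. Then $\sHom_C(Z, Z) = \kk$.

Next, choose finitely many non--surjective maps $\tau^{-1}Z \to Z$ whose span contains all non--surjective ones. By induction, we may assume that $C$ contains their images. Then every map $\tau^{-1}Z \to Z$ which is non--zero in $\sHom_C$ is surjective.

\step{2} Let $\kW$ be the finite set of isomorphism classes of non--homogeneous indecomposable modules of dimension at most $n$. Going through $\kW$ and extending $C$ finitely many times, we arrange that each $W \in \kW$ satisfies one of the following conditions.
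\begin{itemize}
\item[(a)] The module $C$ contains $W$ and counts it.
\item[(b)] No hereditary extension of $C$ contains $W$.
\end{itemize}
For non--injective $W$, this follows from Lemma \ref{L:Count}. An injective $W$ is already contained in $C$, and its multiplicity in $M$ is $\hh(W, M) - \hh(W/\soc W, M)$. In this case we add $W/\soc W$ by induction.

The induction hypothesis shows that $\dim W = n$ in case (b).

\step{3} Write $Z$ as the cokernel of an admissible morphism $C_1 \to C_0$. The admissible morphisms form a non--empty open subset $U$ of $\Hom_A(C_1, C_0)$. For $f \in U$, put $Z_f := \Cok(f)$. For all $C' \in \add(C)$ we have
\begin{equation}\label{E:Constant}
\hh(C', Z_f) = \hh(C', C_0) - \hh(C', C_1) = \hh(C', Z).
\end{equation}
In particular, $\dim Z_f = n$. Since $Z \notin \add(C)$, no $Z_f$ has a direct summand of type (a). So each $Z_f$ is either a direct sum of homogeneous modules or a module of type (b). We claim that the first case occurs.

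Otherwise, there are only finitely many isomorphism classes of modules $Z_f$. By the uniqueness of minimal approximations, these classes correspond to the orbits of $\Aut(C_0) \times \Aut(C_1)$ on $U$. So the orbit of some $f$ is dense. Its stabilizer is open in the kernel of the linear map
\[
\End_A(C_0) \times \End_A(C_1) \lar \Hom_A(C_1, C_0), \qquad (a, b) \mapsto af - fb.
\]
Counting dimensions, we see that this map is surjective. By (\ref{E:ExtC}), its cokernel is $\Ext_C(Z_f, Z_f)$. Proposition \ref{P:Extend}(1) now contradicts condition (b).

\step{4} By Step 3, we have $\tau^{-1}Z_f \cong Z_f$ for some $f \in U$. Lemma \ref{L:Large} and (\ref{E:Constant}) give $\dim \tau^{-1}Z = n$.

By Proposition \ref{P:Extend}(1), we have $\Ext_C(Z, Z) \ne 0$. So, by (\ref{E:AR}), some map $\tau^{-1}Z \to Z$ is non--zero in $\sHom_C$. It is surjective by Step 1, hence an isomorphism. Thus $Z$ is homogeneous and $\sHom_C(Z, Z) = \kk$. Proposition \ref{P:Extend}(2) yields a hereditary extension containing $Z$, a contradiction.

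Finally, large hereditary modules exist by Lemma \ref{L:Large}, and they are generator--cogenerators. Hence $r_A(Z) \le 3$.
\end{proof}

\section{Wild algebras and Koszul complexes}\label{S:Wild}

In this section, $A$ is a wild algebra and $n \ge 1$. We need two standard results about infinite dimensional modules.

The first one is Drozd's theorem in the form proved in \cite[\S\S 22--27]{BSZ}; see also \cite{CB91}. It provides an $A$--$\kk\langle x, y\rangle$--bimodule, free of finite rank on the right, whose tensor functor preserves indecomposability of modules of \emph{arbitrary} dimension. Compose this functor with the usual full embedding of $\kk[u_1, \dots, u_n]$--modules into $\kk\langle x, y\rangle$--modules. We get an $A$--$\kk[u_1, \dots, u_n]$--bimodule $L$, free of finite rank on the right, such that
\[
G := L \otimes_{\kk[u_1, \dots, u_n]} K, \qquad K := \kk(u_1, \dots, u_n),
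\]
is an indecomposable $A$--module. Since $\dim_K G < \infty$, the module $G$ has finite length over $\End_A(G)$.

The second result concerns such indecomposable modules of finite endolength; see \cite[\S 4]{CB92} or \cite[Section 4.4]{Prest}. The ring $\End_A(G)$ is local, and every $\End_A(G)$--submodule of $G^N$ has the form $P(G)$ for a \emph{definable} subfunctor $P(M) \subseteq M^N$. Here definable means that $P(M)$ is a projection of the solution set of a fixed finite system of homogeneous $A$--linear equations. Definable functors are finitely presented.

\begin{lemma}\label{L:Operators}
There exist finitely presented functors $P_0, \dots, P_n$ from $A\md$ to vector spaces, and natural transformations $x_0, \dots, x_n\colon P_j \to P_{j+1}$ for $0 \le j < n$ satisfying $x_lx_m = x_mx_l$, with the following property. For every non--zero $g \in \kk[t_1, \dots, t_n]$, there is a finite dimensional module $M$ such that
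\begin{itemize}
\item $P_0(M) \ne 0$ and all maps $x_0\colon P_j(M) \to P_{j+1}(M)$ are bijective;
\item the operator $g(x_0^{-1}x_1, \dots, x_0^{-1}x_n)$ on $P_0(M)$ is invertible.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Delta$ be the residue division ring of $\End_A(G)$. It contains $K$. Let $V$ be a simple $\End_A(G)$--submodule of $G$. Then $V \cong \Delta$, so $\Delta$ has finite left dimension over $K$. Hence $\Delta$ satisfies a polynomial identity, and by Kaplansky's theorem it is finite over its center. So every element of $K$ is algebraic over this center. Consequently, the center contains elements $z_1, \dots, z_n$ which are algebraically independent over $\kk$. They act on $V$ and commute with $\End_A(G)$.

Let $\Sigma_j$ be the set of monomials in $z_1, \dots, z_n$ of degree at most $n - j$, and put $z_0 = 1$. For any module $M$, define
\[
x_l\colon M^{\Sigma_j} \lar M^{\Sigma_{j+1}}, \qquad (v_\mu)_{\mu \in \Sigma_j} \mapsto (v_{z_l\mu})_{\mu \in \Sigma_{j+1}} \qquad (0 \le l \le n).
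\]
These maps commute. Choose a definable subfunctor $P_0(M) \subseteq M^{\Sigma_0}$ with
\[
P_0(G) = \bigl\{(\mu v)_{\mu \in \Sigma_0} \,\big|\, v \in V\bigr\},
\]
and put $P_{j+1} := \sum_l x_l(P_j)$. Then each $P_j$ is definable. Moreover, $P_j(G) \cong V$, and under these isomorphisms $x_l$ acts as $z_l$.

Thus $G$ has both required properties, since $g(z_1, \dots, z_n)$ is a non--zero element of $\Delta$. These properties are rank conditions on finitely many matrices over $\kk[u_1, \dots, u_n]$. Hence they also hold for the fiber $M$ of $L$ at a general point of $\kk^n$.
\end{proof}

\begin{theorem}\label{T:Wild}
Let $A$ be a wild algebra. For every $n \ge 1$, there exists a module $Z$ with $r_A(Z) \ge n+2$.
\end{theorem}

\begin{proof}
Each functor $P_j$ has a resolution
\[
0 \lar \Hom_A(Z_j'', -) \lar \Hom_A(Z_j', -) \lar \Hom_A(Z_j, -) \lar P_j \lar 0.
\]
Let $Z$ be the direct sum of $A$, $\DD A$ and all modules $Z_j, Z_j', Z_j''$. By the $3 \times 3$ lemma, each $P_j$ takes $Z$--exact sequences to exact ones.

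Put $S = \kk[t_1, \dots, t_n]$, and let $e_1, \dots, e_n$ be a basis of $\kk^n$. For $M \in A\md$, consider the complex $\kK^\bullet(M)$ of free $S$--modules given by
\[
\kK^j(M) := P_j(M) \otimes \textstyle\bigwedge^j \kk^n \otimes S, \qquad d := \sum_{l=1}^n (x_l - t_lx_0) \otimes (e_l \wedge -).
\]
It is functorial in $M$, and it takes $Z$--exact sequences to exact sequences of complexes.

Suppose that $C$ contains $Z$ and that $\gldim \End_A(C) \le n+1$. Choose a non--zero $g \in S$ such that the cohomology of $\kK^\bullet(C)$ becomes free after inverting $g$. Let $M$ be the module given by Lemma \ref{L:Operators} for this $g$.

Then $\kK^\bullet(M)$ is the Koszul complex of the commuting operators $x_0^{-1}x_l - t_l$ on $P_0(M) \otimes S$. So it is quasi--isomorphic to a shift of the finite length module $P_0(M)$, on which $t_l$ acts as $x_0^{-1}x_l$. Let $\mathfrak{m}$ be a maximal ideal in the support of this module. Then $g \notin \mathfrak{m}$.

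On the other hand, $M$ has a $\Hom_A(C,-)$--exact resolution
\[
0 \lar C_{n-1} \lar \dots \lar C_0 \lar M \lar 0
\]
with terms in $\add(C)$. Each $\kK^\bullet(C_i)_\mathfrak{m}$ is quasi--isomorphic to a direct sum of shifts of free $S_\mathfrak{m}$--modules. So $P_0(M)_\mathfrak{m}$ is obtained from such direct sums by $n-1$ cones. By the ghost lemma, its projective dimension is at most $n-1$; see \cite{KK, RouquierDim}. But a non--zero $S_\mathfrak{m}$--module of finite length has projective dimension $n$. This contradiction proves the theorem.
\end{proof}

Together with Theorem \ref{T:Tame}, this completes the proof of Theorem \ref{T:Main}.

\begin{example}
Let $A_n = \kk[\varepsilon_1, \dots, \varepsilon_n]/(\varepsilon_1, \dots, \varepsilon_n)^2$. Then $|r_{A_1}| = 2$, $|r_{A_2}| = 3$ and $|r_{A_n}| = \infty$ for $n \ge 3$. By contrast, all these algebras have derived dimension one \cite{BD}.
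\end{example}

\section{Applications to derived categories and degenerations}\label{S:Applications}

\subsection{Derived categories of gentle algebras}
Let $\widehat{A}$ be the repetitive algebra of $A$. For an integer $N \ge 0$, the $\widehat{A}$--modules supported in the degrees $-N, \dots, N$ are the modules over a finite dimensional algebra $\widehat{A}_N$. If $A$ is gentle, these algebras are special biserial \cite{Schroer}, and hence tame \cite{WW}.

\begin{corollary}\label{C:Derived}
Let $A$ be an algebra of finite global dimension such that all $\widehat{A}_N$ are tame, for instance a gentle one. For every $Z \in D^b(A\md)$ and $m \ge 0$, there exists $C \in D^b(A\md)$ containing $Z$ with the following property. Every complex $X$ with cohomology in degrees $-m, \dots, m$ fits into an exact triangle
\[
C_1 \lar C_0 \lar X \lar C_1[1], \qquad C_0, C_1 \in \add(C),
\]
such that every morphism $C \to X$ factors through $C_0$.
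\end{corollary}

\begin{proof}
By \cite{Happel}, the category $D^b(A\md)$ is equivalent to the stable category of $\widehat{A}$--modules, and $A$--modules correspond to modules supported in degree zero. A syzygy or cosyzygy enlarges the support by at most one step. Every connecting morphism in the stable category is realized by an extension of the given modules. So, for $N$ large enough, $Z$ and all complexes $X$ in question are represented by $\widehat{A}_N$--modules. Apply Theorem \ref{T:Tame} to $\widehat{A}_N$ and pass to the stable category.
\end{proof}

In \cite{BD}, every complex is written as a cone using one particular generator. Corollary \ref{C:Derived} shows that, in a fixed range of degrees, the first map to $X$ can moreover be made an approximation with respect to any prescribed object.

\subsection{Cones of dimension vectors and degenerations}
Let $C$ be a hereditary generator, and let $\Theta$ be the functor from Section \ref{S:Generalities}. For $M$ with admissible presentation $C_1 \to C_0$, put
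\[
[M] := [C_0] - [C_1] \in K_0(\add(C)).
\]
A covariant functor $\Theta'$ from $\add(C)$ to finite dimensional vector spaces defines a linear form $\dim \Theta'$ on $K_0(\add(C))$.

We use the following consequence of King's semi--invariant criterion; see \cite{Fei, AsaiIyama}. For $\theta \in K_0(\add(C))$, the conditions below are equivalent.
\begin{itemize}
\item We have $\dim \Theta'(\theta) \ge 0$ for all subfunctors $\Theta' \subseteq \Theta$.
\item Some positive multiple of $\theta$ equals $[C_0] - [C_1]$ for a morphism $f\colon C_1 \to C_0$ with $\Theta(f)$ injective.
\end{itemize}
Thus the rational cone spanned by the classes $[M]$ is cut out by the finitely many inequalities $\dim \Theta' \ge 0$.

\begin{corollary}
Let $A$ be tame and let $Z_1, \dots, Z_s$ be $A$--modules. Then the vectors $\bigl(\hh(Z_1, M), \dots, \hh(Z_s, M)\bigr)$, for $M \in A\md$, span a rational polyhedral cone.
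\end{corollary}

\begin{proof}
Choose a hereditary generator $C$ containing all $Z_i$. Then $\hh(Z_i, M)$ is a linear function of $[M]$.
\end{proof}

Recall that $M$ \emph{degenerates} to $N$ if $N$ lies in the closure of the orbit of $M$ in the module variety. The module $M$ \emph{virtually degenerates} to $N$ if $M \oplus Y$ degenerates to $N \oplus Y$ for some $Y$. The comparison of these orders with the Hom--order goes back to Riedtmann \cite{Riedtmann}.

\begin{corollary}
Let $A$ be tame and let $M, N$ be modules of the same dimension. Then $\hh(M, X) \le \hh(N, X)$ for all $X$ if and only if $M^n$ virtually degenerates to $N^n$ for some $n \ge 1$.
\end{corollary}

\begin{proof}
The ``if'' part follows from semi--continuity. Conversely, choose a hereditary generator $C$ containing $M \oplus N$. The function $\varphi(X) := \hh(N, X) - \hh(M, X)$ is linear in $[X]$ and non--negative. By Farkas' lemma, $n\varphi = \dim \Theta'$ for some $n \ge 1$ and some direct sum $\Theta'$ of subfunctors of $\Theta$.

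Choose $g\colon C' \to C''$ in $\add(C)$ such that the functor $F := \Cok\bigl(\Hom_A(g, -)\bigr)$ restricts to $\Theta'$ on $\add(C)$. Let $f$ be an admissible presentation of $X$. Then $F(X) = \Cok\bigl(\Theta'(f)\bigr)$, and $\Theta'(f)$ is injective. Hence $\dim F(X) = n\varphi(X)$. In particular, $F(\DD A) = 0$, so $g$ is injective.

Let $Q$ be the cokernel of $g$. For all $X$ we get
\[
\hh(C', X) - \hh(C'', X) + \hh(Q, X) = n\hh(N, X) - n\hh(M, X).
\]
A module $Y$ is determined by the function $\hh(Y, -)$; see \cite{AuslanderHom}. Therefore $M^n \oplus C' \oplus Q \cong N^n \oplus C''$. Since $C''$ degenerates to $C' \oplus Q$, the module $M^n \oplus C''$ degenerates to $N^n \oplus C''$.
\end{proof}

\end{document}
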